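\documentclass[10pt]{article}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\newcommand{\bZ}{\mathbf{Z}}\newcommand{\bF}{\mathbf{F}}\newcommand{\bQ}{\mathbf{Q}}\newcommand{\bS}{\mathbf{S}}
\newcommand{\K}{\mathrm{K}}\newcommand{\KH}{\mathrm{KH}}\newcommand{\TC}{\mathrm{TC}}\newcommand{\TP}{\mathrm{TP}}
\newcommand{\THH}{\mathrm{THH}}\newcommand{\N}{\mathrm{N}}\newcommand{\G}{\mathrm{G}}\newcommand{\F}{\mathrm{F}}
\newcommand{\D}{\mathrm{D}}\renewcommand{\H}{\mathrm{H}}\newcommand{\Fil}{\mathrm{Fil}}\newcommand{\dR}{\mathrm{dR}}
\newcommand{\can}{\mathrm{can}}\newcommand{\Sk}{\mathrm{Sk}}\newcommand{\m}{\mathfrak{m}}\newcommand{\eps}{\varepsilon}
\newcommand{\cO}{\mathcal{O}}\newcommand{\rk}{\operatorname{rk}}\newcommand{\Spec}{\operatorname{Spec}}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
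\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{remark}[theorem]{Remark}
\newtheorem{example}[theorem]{Example}
\newtheorem{construction}[theorem]{Construction}

\title{On the $\K$-theory of finite rings and of singularities}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
\noindent
We show that $p$-adic $\K$-theory detects every singularity of a finitely generated ring. We prove Vorst's conjecture in mixed characteristic, except at hypersurface singularities over an unramified base, where we prove it with a larger bound. In particular, finitely generated $\K$-regular rings are regular. We also prove that the Lichtenbaum--Quillen property characterizes regularity.

For finite rings, we extend the even vanishing theorem of Antieau, Krause, and Nikolaus to every embedding dimension, and we show that the growth of the $\K$-groups detects both complete intersections and chain rings.
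\end{abstract}

\tableofcontents

\section{Introduction}

Rings are commutative and $p$ is a prime. We call a ring \emph{arithmetic} if it is finitely generated over $\bZ$ or over the ring of integers $\cO_K$ of a finite extension $K$ of $\bQ_p$. Finite rings are examples.

Let $B$ be a noetherian local ring with maximal ideal $\m$, perfect residue field $k$ of characteristic $p$, and embedding dimension $c$. Its completion has the form $\widehat B=P/I$, where
\[
P=W(k)[[z_1,\dots,z_c]]/(p-h),\qquad h\in(z_1,\dots,z_c),\qquad I\subseteq(z_1,\dots,z_c)^2.
\]
The ring $P$ is regular of dimension $c$. Let $\eps$ be the minimal number of generators of $I$. Then $B$ is regular if and only if $\eps=0$, and it is a complete intersection if and only if $\eps=c-\dim B$. We call $B$ \emph{ramified} if $p\in\m^2$; this includes all $\bF_p$-algebras. If $B$ is unramified we take $h=z_1$. Put $\nu=1$ in the ramified case and $\nu=p$ otherwise.

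\subsection{Results}

Antieau, Krause, and Nikolaus \cite{AKN} reduced the $\K$-theory of finite local rings with $c=1$ to linear algebra, and found that the even $\K$-groups eventually vanish. We ask what $\K$-theory sees of an arbitrary finite ring and, more generally, of an arbitrary singular point. Our answers come from classes in syntomic cohomology of degree close to $c$.

A ring $R$ is \emph{$\K_n$-regular} if $\K_n(R)\cong\K_n(R[t_1,\dots,t_s])$ for all $s$, and \emph{$\K$-regular} if this holds for all $n$. Vorst \cite{Vorst} conjectured that a $\K_{d+1}$-regular algebra of dimension $d$, essentially of finite type over a field, is regular. Kerz, Strunk, and Tamme \cite{KST} asked whether this remains true without a base field.

\begin{theorem}\label{thm:vorst}
Let $B$ be the local ring of an arithmetic ring at a maximal ideal containing $p$, and let $d=\dim B$. Suppose that $B$ is not regular.
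\begin{enumerate}
\item[(a)] If $B$ is ramified, or if $c\geq d+2$, then $B$ is not $\K_{d+1}$-regular.
\item[(b)] In the remaining case, where $B$ is an unramified hypersurface, it is not $\K_{d+2p-1}$-regular.
\end{enumerate}
\end{theorem}

Closed points of residue characteristic zero are covered by \cite{CHW}, and $\K_n$-regularity passes to localizations. So we obtain the following.

\begin{corollary}
Every $\K$-regular arithmetic ring is regular. If $K/\bQ_p$ is ramified, then every $\K_{d+1}$-regular finitely generated $\cO_K$-algebra of dimension $d$ is regular.
\end{corollary}

The second theorem is a converse to the Lichtenbaum--Quillen conjecture. For $\bF_p$-algebras it is a converse to the vanishing theorem of Geisser and Levine \cite{GL}.

\begin{theorem}\label{thm:LQ}
For an arithmetic ring $R$, the following are equivalent:
\begin{enumerate}
\item[(a)] $R$ is regular at every prime ideal containing $p$;
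\item[(b)] $\K_r(R;\bZ/p)\to\K_r(R[1/p];\bZ/p)$ is an isomorphism for $r\gg0$;
\item[(c)] $\K(R)/p\to L_{K(1)}\K(R)/p$ is an isomorphism on $\pi_r$ for $r\gg0$.
\end{enumerate}
\end{theorem}

The even vanishing theorem of \cite{AKN} says that $\H^2(\bZ_p(i)(\cO_K/\varpi^n))=0$ for large $i$. Its general form is as follows.

\begin{theorem}[The top vanishing theorem]\label{thm:top}
Let $R$ be a finitely generated $\bZ/p^n$-algebra with embedding dimension at most $c$ at every closed point. Then $\H^j(\bZ_p(i)(R))=0$ for $j>c+1$, and
\[
\H^{c+1}(\bZ_p(i)(R))=0\qquad\text{for }i>p^n+c.
\]
\end{theorem}

One degree lower, the cohomology is large. For a finite abelian group $M$, write $\rk M=\dim_{\bF_p}M/p$.

\begin{theorem}\label{thm:growth}
Let $B$ be a finite local ring with residue field $\bF_{p^f}$, and assume that $B$ is not a field. Then
\[
\liminf_{i\to\infty}\frac{\rk\K_{2i-c}(B)}{i^{\eps}}\geq\frac{f\,(1-p^{-\eps})}{\nu\,\eps!}.
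\]
If $B$ is a complete intersection, then $\rk\K_r(B)=O(r^c)$.
\end{theorem}

For a finite local ring $\eps\geq c$, with equality exactly for complete intersections. Hence:

\begin{corollary}
A finite local ring $B$ is a complete intersection if and only if $\rk\K_r(B)=O(r^c)$. It is a chain ring if and only if $\rk\K_r(B)=O(r)$. If $c$ is even and positive, then every even $\K$-group of large degree is nonzero.
\end{corollary}

\begin{example}
For $\bZ/9$ the asymptotic lower bound is $2i/9$. The tables of \cite{AKN} give $\rk\K_{71}(\bZ/9)=8=2\cdot36/9$. For $\bZ[x]/(p^2,x^2)$, the ranks of the even $\K$-groups grow quadratically.
\end{example}

\begin{remark}
We do not reach Vorst's bound $d+1$ in Theorem \ref{thm:vorst}(b). We also do not determine the exact growth for rings which are not complete intersections, nor whether the even $\K$-groups can eventually vanish when $c\geq3$ is odd.
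\end{remark}

\subsection{History}

Vorst proved his conjecture in dimension at most one. Corti\~nas, Haesemeyer, and Weibel \cite{CHW} proved it in characteristic zero. Geisser and Hesselholt \cite{GH} proved it over perfect fields of characteristic $p$ assuming resolution of singularities, an assumption removed in \cite{KST}. In mixed characteristic, \cite{KST} treats dimension one with perfect residue fields of odd characteristic. We know of no earlier result for general singularities in higher dimension, even under the hypothesis of full $\K$-regularity.

As in \cite{GH}, we exhibit a symbol which has nonzero trace and which dies in homotopy $\K$-theory $\KH$. In characteristic $p$ it dies because $\KH$ mod $p$ vanishes above the dimension. That vanishing fails in mixed characteristic. We use instead Elmanto's observation \cite{Elm} that $\TC/p$ is $\mathbf A^1$-contractible, together with the fact that two variables suffice to contract it.

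Bhatt and Mathew \cite{BM} characterized regularity by a condition on $\THH$. Theorem \ref{thm:LQ} is an analogue for $\K$-theory itself. The classes behind Theorems \ref{thm:LQ} and \ref{thm:growth}, top forms times divided powers of relations, go back to the work of Avramov and Vigu\'e-Poirrier on Hochschild homology \cite{AV}. We lift them to $\K$-theory using two ideas from \cite{AKN}: crystalline degeneration, and the use of the Cartier isomorphism in a range where the canonical map is negligible.

For $\bZ/p^n$, sharper results are due to Hahn, Levy, and Senger \cite{HLS} and to Krause and Senger \cite{KS}. Truncated polynomial algebras in several variables were studied in \cite{AGHL}.

\paragraph{Organization.} Section \ref{sec:strategy} collects the inputs. Section \ref{sec:koszul} analyzes top-degree prismatic cohomology. Section \ref{sec:top} proves Theorem \ref{thm:top} and constructs the classes used in Section \ref{sec:growth} to prove Theorems \ref{thm:growth} and \ref{thm:LQ}. Section \ref{sec:vorst} proves Theorem \ref{thm:vorst}; it depends only on Section \ref{sec:reductions} and Lemma \ref{lem:THH}.

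\section{Strategy}\label{sec:strategy}

All of our classes are shown to be nonzero by their images in $\THH(B;k)=\THH(B)\otimes_Bk$. This section sets up the comparisons which connect that target with $\K$-theory.

\subsection{General reductions}\label{sec:reductions}

We use nonconnective $\K$-theory and write $L=L_{K(1)}$. Fix unital pairings of $\bS/p^2$ with $\bS/p^2$ and with $\bS/p$. Fix also a $v_1$-periodic element $v\in\pi_{2b(p-1)}(\bS/p^2)$, where $b=p^2$. Then $LX/p=v^{-1}X/p$ for any spectrum $X$. The fiber of $X/p\to LX/p$ is bounded above if and only if $v$ acts bijectively on $\pi_r(X/p)$ for $r\gg0$. Denote this fiber by $Y_\K(A)$ for $X=\K(A)$ and by $Y_\TC(A)$ for $X=\TC(A)$. The trace gives a cofiber sequence
\[
Y_\K(A)\longrightarrow Y_\TC(A)\longrightarrow C(A),
\]
in which $C(A)$ is the mod $p$ cofiber of the map from $\K$-theory to Selmer $\K$-theory.

\begin{theorem}[{Clausen--Mathew \cite[Thm.~1.2]{CM}}]\label{thm:CM}
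If $A$ is an arithmetic ring, then $C(A)$ is bounded above.
\end{theorem}

We need the following precise form, which has the same proof. The $p$-rank of a field $\kappa$ of characteristic $p$ is $\log_p[\kappa:\kappa^p]$.

\begin{lemma}\label{lem:C}
Let $A$ be noetherian of finite dimension and let $D\geq3$. Suppose that its residue fields of characteristic different from $p$ have $\mathrm{cd}_p\leq D$, and that those of characteristic $p$ have $p$-rank at most $D-1$. Then $\pi_jC(A)=0$ for $j>D-2$, and $\pi_{D-2}C(A)$ injects into $\prod_\kappa\pi_{D-2}C(\kappa)$, the product over the residue fields of $A$.
\end{lemma}

\begin{proof}
Let $\K^{\inf}$ be the fiber of the trace. Then $C$ is the cofiber of $\K^{\inf}/p\to L\K^{\inf}/p$. By \cite{CMM}, $\K^{\inf}/p$ commutes with filtered colimits, and its version formed with connective $\K$-theory is invariant for henselian pairs. A henselian local ring $\cO$ has $\K_{-1}(\cO)=0$ \cite{Dri}. So, if $\kappa$ is its residue field, $\pi_jC(\cO)\cong\pi_jC(\kappa)$ for $j\geq1$.

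Now $C$ is a Nisnevich sheaf on $\Spec A$, and it is hypercomplete because $A$ has finite dimension \cite{CM}. Both assertions therefore follow once $\pi_jC(\kappa)=0$ for $j>D-2$ and all fields $\kappa$ satisfying the hypothesis.

In characteristic different from $p$ we have $\TC(\kappa)/p=0$. The vanishing is then the Lichtenbaum--Quillen conjecture for $\kappa$, a consequence of the norm residue theorem \cite{RO,CM}: the map $\K(\kappa)/p\to L\K(\kappa)/p$ is bijective on $\pi_j$ for $j\geq D-1$ and injective for $j=D-2$. In characteristic $p$, the group $\pi_jC(\kappa)$ is a quotient of $\Omega^{j+1}_\kappa$ \cite{GL,CMM}, which is zero for $j>D-2$.
\end{proof}

\subsection{Prismatic and syntomic cohomology}

For an animated ring $A$, let $\N^n\{i\}=\N^n\{i\}(A)$ be the \emph{mod $p$ reduction} of the $n$th Nygaard filtered piece of the Nygaard-complete absolute prismatic cohomology of $A$, with Breuil--Kisin twist $i$. Let $\G^n(A)$ be the integral $n$th Nygaard graded piece. It is a $p$-complete $A$-module, independent of the twist, and $\G(A)=\bigoplus_n\G^n(A)$ is a graded algebra. We have
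\[
\bF_p(i)(A)=\mathrm{fib}\bigl(\can-\varphi\colon\N^i\{i\}\to\N^0\{i\}\bigr).
\]
We use the following facts.
\begin{enumerate}
\item[(P1)] The $p$-completions of $\THH$, $\TC^-$, $\TP$, and $\TC$ carry compatible complete multiplicative filtrations $\Fil^\star$. The $i$th graded pieces of $\THH$, $\TC^-/p$, $\TP/p$, and $\TC$ are the $2i$-fold shifts of $\G^i$, $\N^i\{i\}$, $\N^0\{i\}$, and $\bZ_p(i)$ \cite{BMS,BL}.
\item[(P2)] The class $v_1\in\H^0(\bF_p(p-1)(\bZ_p))$ comes from a class $\mu\in\H^0(\N^p\{p-1\})$, and $v_1$ generates the Hodge--Tate ideal mod $p$ \cite[\S2]{BM}, \cite[\S6]{AKN}. Consequently, for $n\geq i$, the map $\varphi\colon\N^n\{i\}\to\N^0\{i\}$ factors through multiplication by $v_1^{n-i}$, and hence through $\N^{p(n-i)}\{i\}$.
\item[(P3)] For a perfect field $k$, B\"okstedt's theorems give $\THH_*(k)=k[u]$ and $\THH_*(W(k);k)=k[\mu]\otimes\Lambda(\lambda)$. Here $u$ has weight $1$ and cohomological degree $0$, while $\mu$ and $\lambda$ have weight $p$ and cohomological degrees $0$ and $1$. Up to a unit, $\mu$ maps to $u^p$.
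\item[(P4)] Over $\bF_p$ the twists are trivial, $\N^0$ is derived de Rham cohomology $\dR$ up to completion, and $\mu$ is represented by $p^p$ up to a unit. Before reduction mod $p$, the quotient of the $n$th Nygaard piece by $p$ times the $(n-1)$st is the Hodge filtered piece $\Fil^n_{\mathrm H}\dR$. The divided Frobenius identifies $\G^n$ with the conjugate filtered piece $\Fil_n^{\mathrm{conj}}\dR$ \cite[\S8]{BMS}.
\item[(P5)] Over $\bZ/p^n$ one has $v_1^{[n]_p}=0$, where $[n]_p=(p^n-1)/(p-1)$ \cite[Thm.~1.8]{AKN}.
\end{enumerate}

\begin{remark}\label{rem:top}
Suppose that $\G^n(A)/p\in\D^{\leq c}$ for all $n$. By completeness, every $\N^n\{i\}$ lies in $\D^{\leq c}$ and every $\bZ_p(i)$ lies in $\D^{\leq c+1}$. The group $\H^{c+1}(\bF_p(i))$ is the cokernel of $\can-\varphi$ on $\H^c$. Moreover,
\[
\pi_{2i-c}\Fil^i\TC^-/p=\H^c(\N^i\{i\}),\qquad\pi_{2i-c}\Fil^i\TP/p=\H^c(\N^0\{i\}),
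\]
and every class in $\H^c(\bZ_p(i))$ lifts to $\pi_{2i-c}\Fil^i\TC$.
\end{remark}

\begin{lemma}\label{lem:trans}
For a map $A\to A'$ of animated rings, $\G^n(A')$ has a finite filtration whose graded pieces are the $p$-completions of
\[
\G^{n-m}(A)\otimes_A\Lambda^mL_{A'/A}[-m],\qquad0\leq m\leq n.
\]
The piece with $m=0$ is a subobject, and the filtration is compatible with the action of $\G(A)$.
\end{lemma}

\begin{proof}
The map $\THH\to\mathrm{HH}$ induces a map $\G(A')\otimes_{\G(A)}A\to\bigoplus_m\Lambda^mL_{A'/A}[-m]$. If $A'$ is a polynomial $A$-algebra, it is a $p$-adic equivalence by the K\"unneth formula $\G(A[x])\simeq\G(A)\otimes\Omega^*_{\bZ[x]}$. The general case follows by sifted colimits. Now filter $\G(A)$ by weight and tensor with $\G(A')$ over $\G(A)$.
\end{proof}

\section{Koszul models}\label{sec:koszul}

Let $B$ be a local ring as in the introduction, and choose minimal generators $f_1,\dots,f_\eps$ of $I$. We approximate $\widehat B$ by the animated ring
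\[
Q=P\otimes^{\mathrm L}_{\bZ[y_1,\dots,y_\eps]}\bZ,
\]
where $y_j$ maps to $f_j$ in $P$ and to $0$ in $\bZ$. Its underlying complex is the Koszul complex on the $f_j$, so $\pi_0Q=\widehat B$. We define a bigraded $k$-vector space
\[
\Theta=\begin{cases}
k[u]\otimes\Lambda(dz_1,\dots,dz_c)\otimes\Gamma(y_1,\dots,y_\eps)&\text{if $B$ is ramified,}\\
k[\mu]\otimes\Lambda(\lambda,dz_2,\dots,dz_c)\otimes\Gamma(y_1,\dots,y_\eps)&\text{if $B$ is unramified.}
\end{cases}
\]
Here $\Gamma$ denotes divided powers. The classes $dz_j$ and $y_j$ have weight $1$ and cohomological degrees $1$ and $0$. An element of weight $w$ and cohomological degree $e$ has topological degree $2w-e$. In both cases the largest cohomological degree is $c$. Let $h(i)$ be the dimension of $\Theta$ in weight $i$ and cohomological degree $c$. Counting monomials gives
\begin{equation}\label{eq:h}
h(i)\sim\frac{i^\eps}{\nu\,\eps!}\qquad\text{if }\eps\geq1.
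\end{equation}

\subsection{Coefficients in the residue field}

The next lemma is a case of Brun's spectral sequence \cite{Brun}; we give a direct proof.

\begin{lemma}\label{lem:THH}
As a topologically graded vector space, $\THH_*(Q;k)\cong\Theta$, and the product of the $c$ exterior generators is nonzero. The map $\THH_*(Q;k)\to\THH_*(\widehat B;k)\cong\THH_*(B;k)$ is injective.
\end{lemma}

\begin{proof}
For an animated ring $A$ with a surjection to $k$, put $T_A=k\otimes_A^{\mathrm L}k$. We have $\THH(A;k)=k\otimes_{k\otimes_\bS A}k$. So the map $A\to k\otimes_\bS A$ gives a ring map $T_A\to\THH(A;k)$, and
\[
\THH(A;k)\otimes_{T_A}k\simeq\THH(k).
\]
A map of connective $T_A$-modules which becomes an equivalence after tensoring with $k$ is an equivalence. Hence, for a map $A\to A'$ of such rings,
\begin{equation}\label{eq:bc}
\THH(A';k)\simeq T_{A'}\otimes_{T_A}\THH(A;k).
\end{equation}

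Tate's construction gives $\pi_*T_Q=\Lambda(dz_1,\dots,dz_c)\otimes\Gamma(y_1,\dots,y_\eps)$. Its first two steps begin the acyclic closure of $k$ over $\widehat B$. That closure is minimal by the theorem of Gulliksen and Schoeller \cite[\S6.3]{Avr}, so $\pi_*T_{\widehat B}=\pi_*T_B$ is a nonzero free $\pi_*T_Q$-module. The last assertion now follows from \eqref{eq:bc}.

Suppose that $B$ is ramified. In the exact sequence
\[
\THH_2(Q;k)\to\THH_2(k)\to\pi_1T_Q\to\THH_1(Q;k),
\]
the last map is the isomorphism $\m/\m^2\to\m/(\m^2,p)$. So $u$ lifts, and the resulting map $T_Q\otimes_kk[u]\to\THH(Q;k)$ is an equivalence. If $B$ is unramified, apply \eqref{eq:bc} to $W(k)\to Q$. The ring $\pi_*T_Q$ is free over $\pi_*T_{W(k)}=\Lambda(dz_1)$, and we conclude by (P3).
\end{proof}

\subsection{Crystalline degeneration}

\begin{construction}\label{con:filt}
Filter $P$ by powers of its maximal ideal and put each $y_j$ in weight $1$. Since the $f_j$ lie in filtration $2$, the associated graded ring of $Q$ is
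\[
Q_0=k[z_1,\dots,z_c]\otimes_k\bigl(k\otimes^{\mathrm L}_{k[y_1,\dots,y_\eps]}k\bigr).
\]
Filtered prismatic cohomology \cite[\S10]{AKNd}, \cite[\S2.2]{AKN} gives filtrations $\F^\star$ on $\G^n(Q)/p$ and $\N^n\{i\}(Q)$. The Frobenius sends $\F^w$ to $\F^{pw}$, and the associated graded objects and maps are those of the graded ring $Q_0$. To be precise, apply these results to the filtered polynomial $P$-algebras in the bar construction defining $Q$. Then take geometric realizations on finite Nygaard quotients, and pass to the Nygaard limit.

These filtrations are complete. Indeed, $\G^n(Q)/p$ is built in finitely many steps from the modules $\Lambda^mL_{Q/\bZ}/p$, and these are perfect filtered modules over the complete filtered ring $Q$.
\end{construction}

\begin{proposition}\label{prop:fiber}
The following hold.
\begin{enumerate}
\item[(a)] The cohomology of $\G(Q)\otimes_Qk$ has the same bigraded dimensions as $\Theta$. In particular, $\G^n(Q)/p\in\D^{\leq c}$.
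\item[(b)] The map $\H^c(\G^i(Q)\otimes_Qk)\to\THH_{2i-c}(Q;k)$ is injective.
\item[(c)] If $\eps\geq1$, the cone of $\mu\colon\G^{n-p}(Q)\otimes_Qk\to\G^n(Q)\otimes_Qk$ has cohomology of total dimension $O(n^{\eps-1})$.
\end{enumerate}
\end{proposition}

\begin{proof}
In each weight, $\G(Q)\otimes_Qk$ has a finite filtration with associated graded $\Theta$, on which $\mu$ acts in the evident way. In the unramified case this is Lemma \ref{lem:trans} for $W(k)\to Q$. In the ramified case, use Construction \ref{con:filt} and then Lemma \ref{lem:trans} for $k\to Q_0$; here $\mu$ acts as $u^p$. This proves (c).

It also bounds the cohomology by $\Theta$. By (P1), that cohomology is the initial page of a spectral sequence converging to $\THH_*(Q;k)$. By Lemma \ref{lem:THH}, the abutment is as large as $\Theta$ in each topological degree. So the bound is attained and the spectral sequence degenerates. This gives (b) and the first part of (a). The second part follows by Nakayama's lemma, as $\G^n(Q)/p$ is a perfect $Q$-module.
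\end{proof}

The next statement says that top-degree prismatic cohomology is spanned by classes of low conjugate filtration and classes of high Nygaard filtration.

\begin{proposition}\label{prop:cartier}
Let $i=j+pa$ with $a\geq1$ and $j\geq c$, and let $1\leq n\leq c+p(j-c+1)$. Then, for the ring $Q$,
\begin{equation}\label{eq:cartier}
\H^c(\N^0\{i\})=\varphi\bigl(\mu^a\,\H^c(\N^j\{i-(p-1)a\})\bigr)+\can\,\H^c(\N^n\{i\}).
\end{equation}
\end{proposition}

\begin{proof}
We must show that the cone of
\[
\alpha\colon\N^j\{i-(p-1)a\}\to\N^0\{i\}/\N^n\{i\},\qquad x\mapsto\varphi(\mu^ax),
\]
lies in $\D^{\leq c-1}$. The map $\alpha$ sends $\F^{\lceil w/p\rceil}$ to $\F^w$. This gives a complete filtration of the cone, and the sum of its graded pieces is the corresponding cone for $Q_0$. A complete filtered complex with graded pieces in $\D^{\leq c-1}$ lies in $\D^{\leq c-1}$. So it suffices to prove \eqref{eq:cartier} for $Q_0$, weight by weight. In a fixed weight no completions intervene.

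By (P4), $\alpha$ is then the divided Frobenius $\varphi/p^j$, up to a unit. All the complexes involved lie in $\D^{\leq c}$. So the two summands in \eqref{eq:cartier} are the images of $\H^c(\Fil_j^{\mathrm{conj}}\dR)$ and of $\H^c(\Fil^n_{\mathrm H}\dR)$. By base change and the K\"unneth formula,
\[
\dR_{Q_0}\simeq\Omega^*_{k[z]}\otimes_k\bigl(k\langle y\rangle\otimes^{\mathrm L}_{k[y]}k\bigr),
\]
where $k\langle y\rangle=\dR_{k/k[y]}$ is the divided power algebra on $y_1,\dots,y_\eps$. The quotient $k\langle y\rangle/(y)$ is spanned by the divided powers $\gamma_{pm}(y)$ for $m\in\mathbf N^\eps$. In $k\langle y\rangle$, the element $\gamma_{pm}(y)$ has conjugate filtration $|m|$ and Hodge filtration $p|m|$ \cite[\S3]{Bhatt}.

Thus $\H^c(\dR_{Q_0})$ is spanned by classes $\eta\otimes\gamma_{pm}(y)$ with $\eta\in\Omega^c_{k[z]}$. Such a class comes from $\Fil^{\mathrm{conj}}_{c+|m|}$ and also from $\Fil_{\mathrm H}^{c+p|m|}$. If $|m|\leq j-c$, it lies in the first summand. Otherwise $c+p|m|\geq n$, and it lies in the second.
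\end{proof}

\subsection{Passage to arithmetic rings}

\begin{proposition}\label{prop:global}
Let $R$ be an arithmetic ring with embedding dimension at most $c$ at every maximal ideal containing $p$. Then $\G^n(R)/p\in\D^{\leq c}$ for all $n$, and Proposition \ref{prop:cartier} holds for $R$. If $B$ is one of these local rings, with embedding dimension exactly $c$ and Koszul model $Q$, then $\H^c(\G^n(R)\otimes_Rk)$ is a quotient of $\H^c(\G^n(Q)\otimes_Qk)$.
\end{proposition}

\begin{proof}
First consider a completed local ring $\widehat B$ of embedding dimension $c$. The complex $L_{\widehat B/Q}$ lies in $\D^{\leq-2}$, so $\Lambda^mL_{\widehat B/Q}[-m]\in\D^{\leq-1}$ for $m\geq1$. By Lemma \ref{lem:trans}, the cone of $\G^n(Q)/p\to\G^n(\widehat B)/p$ lies in $\D^{\leq c-1}$. The same holds for the cone of $\G^n(Q)\otimes_Qk\to\G^n(\widehat B)\otimes_{\widehat B}k$. Hence $\G^n(\widehat B)/p\in\D^{\leq c}$, the maps from $Q$ to $\widehat B$ are surjective on every $\H^c$ in \eqref{eq:cartier}, and \eqref{eq:cartier} holds for $\widehat B$. If the embedding dimension is less than $c$, these groups $\H^c$ vanish.

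The ring $R/p$ is $F$-finite, so $L_{\widehat B/R}/p=0$. By Lemma \ref{lem:trans}, the cohomology modules of $\G^n(R)/p$ are finitely generated and their formation commutes with the base change $R\to\widehat B$. This proves everything except \eqref{eq:cartier} for $R$.

For that, choose a power $q\geq n$ of $p$. If $A$ is a $p$-torsion free quasiregular semiperfectoid ring, then $\N^0\{0\}/\N^n\{0\}$ is an $\bF_p$-algebra. It surjects onto $A/p$ with a kernel whose $n$th power is zero, so its $q$th power map factors through $A/p$. By descent and left Kan extension we get a natural ring map
\[
R/p\to\H^0(\N^0\{0\}/\N^n\{0\})
\]
lifting the $q$th power map. By (P2), $\alpha$ induces a map
\[
\H^c\bigl(\N^j\{i-(p-1)a\}/\N^{j+n}\{i-(p-1)a\}\bigr)\to\H^c\bigl(\N^0\{i\}/\N^n\{i\}\bigr).
\]
Both groups are now $R/p$-modules, and $\alpha(rx)=r^p\alpha(x)$. Both are finitely generated and compatible with base change to $\widehat B/p$, also after restriction along Frobenius. This follows from the same statements for the $\G^m/p$, because Frobenius on $R/p$ is finite and commutes with completion. So the cokernel is a finitely generated module whose completion at every maximal ideal is zero, and it vanishes.
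\end{proof}

\section{The top vanishing theorem}\label{sec:top}

The two summands in \eqref{eq:cartier} play opposite roles. On the classes $\mu^ax$, the canonical map is divisible by $v_1^a$. On $\N^n\{i\}$, the Frobenius is divisible by $v_1^{n-i}$. So, modulo $v_1$, each summand lies in the image of $\can-\varphi$.

\begin{proof}[Proof of Theorem \ref{thm:top}]
The vanishing above degree $c+1$ follows from Proposition \ref{prop:global} and Remark \ref{rem:top}. Suppose that $i\geq c+p+1$. Then $i+1\leq c+p(i-p-c+1)$, so \eqref{eq:cartier} applies with $a=1$ and with Nygaard index $i+1$. Every class in $\H^c(\N^0\{i\})$ therefore has the form $\varphi(\mu x)+\can(y)$ with $y\in\H^c(\N^{i+1}\{i\})$. Modulo the image of $\can-\varphi$, it equals $\can(\mu x)+\varphi(y)$, which is a multiple of $v_1$ by (P2). Thus
\[
v_1\colon\H^{c+1}(\bF_p(i-p+1)(R))\to\H^{c+1}(\bF_p(i)(R))
\]
is surjective. If $i\geq c+p^n+1$, this can be applied $[n]_p$ times, and (P5) gives $\H^{c+1}(\bF_p(i)(R))=0$. As $\bZ_p(i)(R)$ is $p$-complete and lies in $\D^{\leq c+1}$, its top cohomology vanishes too.
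\end{proof}

The same argument produces many classes in degree $c$. Let $R$ be arithmetic, and let $c$ be its largest embedding dimension at a maximal ideal containing $p$. Suppose that $c$ is attained at a singular local ring $B$, with residue field $k=\bF_{p^f}$. Remark \ref{rem:top} gives a trace map
\[
\tau\colon\H^c(\N^i\{i\}(R))\twoheadrightarrow\H^c(\G^i(R)\otimes_Rk)\to\THH_{2i-c}(R;k).
\]

\begin{proposition}\label{prop:lift}
Fix $\beta\geq1$. Let $V_i\subseteq\H^c(\N^i\{i\}(R))$ consist of those $x$ for which $(\can-\varphi)x$ is a multiple of $v_1^\beta$. Then
\[
\liminf_{i\to\infty}\frac{\dim_{\bF_p}\tau(V_i)}{i^\eps}\geq\frac{f\,(1-p^{-\eps})}{\nu\,\eps!}.
\]
\end{proposition}

\begin{proof}
Let $j\geq c$ be the least integer with $j\equiv i\pmod p$ and $i+\beta\leq c+p(j-c+1)$. Then $j=i/p+O(1)$, and $a=(i-j)/p$ is at least $\beta$ for large $i$. Given $x\in\H^c(\N^i\{i\})$, use \eqref{eq:cartier} to write
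\[
(\can-\varphi)x=\varphi(\mu^ax')+\can(y),\qquad y\in\H^c(\N^{i+\beta}\{i\}).
\]
Then $(\can-\varphi)(x+\mu^ax'-y)=\can(\mu^ax')+\varphi(y)$ is a multiple of $v_1^\beta$. So $x+\mu^ax'-y\in V_i$.

We have $\tau(y)=0$. The elements $\tau(\mu^ax')$ lie in a homomorphic image of $\H^c(\G^j(R)\otimes_Rk)$, which has $\bF_p$-dimension at most $fh(j)$ by Propositions \ref{prop:global} and \ref{prop:fiber}(a). The full image of $\tau$ has dimension at least $fh(i)$, by Proposition \ref{prop:fiber}(b) and Lemma \ref{lem:THH}. Hence $\dim\tau(V_i)\geq f(h(i)-h(j))$, and we conclude by \eqref{eq:h}.
\end{proof}

\section{Growth and the Lichtenbaum--Quillen property}\label{sec:growth}

\subsection{Finite rings}

\begin{proof}[Proof of Theorem \ref{thm:growth}]
By the Dundas--Goodwillie--McCarthy theorem, the $p$-part of $\K_r(B)$ is $\TC_r(B;\bZ_p)$ for $r\geq1$.

For the lower bound, take $\beta=1$ and $x\in V_i$ with $i$ large. Write $(\can-\varphi)x=v_1z$. Theorem \ref{thm:top} in weight $i-p+1$ shows that $z=(\can-\varphi)w$ for some $w$. So $x-v_1w$ comes from $\H^c(\bF_p(i))$. By Theorem \ref{thm:top} in weight $i$, it comes from $\H^c(\bZ_p(i))$, and by Remark \ref{rem:top} from $\TC_{2i-c}(B;\bZ_p)$. We have $\tau(v_1w)=0$, because $v_1w$ comes from $\N^{i+1}\{i\}$. Thus $\tau(V_i)$ lies in the image of $\K_{2i-c}(B)$ in a $k$-vector space, and Proposition \ref{prop:lift} gives the bound.

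Now let $B$ be a complete intersection, so that $B=Q$ and $\eps=c$. Write $|M|$ for the total dimension of the cohomology of a complex $M$. The derived reduction $B/p$ is built from finitely many shifted copies of $k$. So Proposition \ref{prop:fiber} shows that $\G^m/p$ lies in $\D^{[-1,c]}$, and that
\[
|\G^m/p|=O(m^c),\qquad|\mathrm{cone}(\mu\colon\G^{m-p}/p\to\G^m/p)|=O(m^{c-1}).
\]
Put $n=2i+1$. By (P2), $\varphi$ strictly raises the Nygaard filtration on $\N^n\{i\}$ and on $\N^{n-p}\{i-p+1\}$. So $\can-\varphi$ is an equivalence on both. Omitting the twists, the cone of $v_1\colon\bF_p(i-p+1)\to\bF_p(i)$ is therefore built from the cones of
\[
v_1\colon\N^{i-p+1}/\N^{n-p}\to\N^i/\N^n\qquad\text{and}\qquad v_1\colon\N^0/\N^{n-p}\to\N^0/\N^n.
\]
These are in turn built from one copy of $\G^i/p$ and $O(i)$ cones of $\mu$ in weights below $n$. So the cone of $v_1$ has total dimension $O(i^c)$. The same holds for the cone of any fixed power of $v_1$. By (P5) some power is zero, whence $|\bF_p(i)(B)|=O(i^c)$.

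Finally, $\bF_p(i)(B)$ lies in $\D^{[-1,c+1]}$. So only boundedly many weights, all of the form $r/2+O(1)$, contribute to $\pi_r(\TC(B)/p)$.
\end{proof}

\subsection{Arithmetic rings}

\begin{proof}[Proof of Theorem \ref{thm:LQ}]
Assume (a). By d\'evissage, the fiber of $\K(R)\to\K(R[1/p])$ is the $\K$-theory of coherent $R/p$-modules. Its mod $p$ homotopy is bounded above by \cite{GL} and localization. This gives (b).

Assume (b). Since $\TC(R[1/p])/p=0$, Theorem \ref{thm:CM} shows that $v$ acts bijectively on $\K_r(R[1/p];\bZ/p)$ for $r\gg0$. The same then holds for $R$, which is (c).

Assume (c), and suppose that (a) fails. By Theorem \ref{thm:CM}, $v$ acts bijectively on $\pi_r(\TC(R)/p)$ for $r\gg0$. This spectrum is a product indexed by the connected components of $\Spec R/p$. After inverting an element of $R$, we may therefore assume that $\Spec R/p$ is connected and contains a singular point of $R$.

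We claim that the largest embedding dimension $c$ at a closed point of $\Spec R/p$ is attained only at singular points. Suppose that it is attained at a regular point, lying on the irreducible component $Z$ of $\Spec R$. Then $Z$ has local dimension $c$ at all its closed points over $p$. By maximality of $c$, these are all regular points of $R$. So $Z$ meets no other component over $p$. By connectedness it contains $\Spec R/p$, which is a contradiction.

We may thus apply Proposition \ref{prop:lift} with $\beta=b$. For all large $i$ there is an $x\in V_i$ with $\tau(x)\neq0$. The complexes $\bZ/p^2(w)(\bZ_p)$ are coconnective, so the image of $v$ in $\TC(\bZ_p)/p^2$ lifts to $\Fil^{b(p-1)}$. Mod $p$, it is detected there by a unit multiple of $v_1^b$ (see \cite[\S6]{AKN}). By Remark \ref{rem:top}, $x$ therefore defines a class $X\in\pi_{2i-c}(\TC^-(R)/p)$ such that
\[
(\can-\varphi)X=vZ\qquad\text{for some }Z\in\pi_*(\TP(R)/p).
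\]

The boundary $\partial Z\in\pi_*(\TC(R)/p)$ is killed by $v$, so it is zero for large $i$. Hence $Z=(\can-\varphi)U$ for some $U$, and $X-vU$ comes from $\pi_{2i-c}(\TC(R)/p)$. That group consists of multiples of $v$, so $X$ is a multiple of $v$. But $\THH(R)$ is a $\bZ$-module, so $v$ acts as zero on its mod $p$ homotopy. Thus $\tau(x)=0$, a contradiction.
\end{proof}

\section{Vorst's conjecture}\label{sec:vorst}

Let $B$ be as in Theorem \ref{thm:vorst}, and let $S$ be its strict henselization. It has the same dimension $d$ and the same embedding dimension $c$, and it is ramified if and only if $B$ is. Let $F$ be the fraction field of the strict henselization of $\bZ_{(p)}$, or of $\cO_K$, according to the base ring. It has cohomological dimension at most $1$. By the dimension formula:
\begin{itemize}
\item $S[1/p]$ is a filtered colimit of finitely generated $F$-algebras of dimension at most $d-1$;
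\item $S/p$ is a filtered colimit of finitely generated $\bF_p$-algebras of dimension at most $d$;
\item if $S'$ is the quotient of $S$ by its $p$-power torsion, then $S'/p$ is such a colimit with dimension at most $d-1$.
\end{itemize}

\subsection{Products of odd classes}

\begin{lemma}\label{lem:odd}
A product of $d+1$ classes of odd degree in $\K_*(S)$ maps to zero in $\pi_*(L\K(S)/p)$.
\end{lemma}

\begin{proof}
By Bhatt, Clausen, and Mathew \cite{BCM}, $L\K(S)\simeq L\K(S[1/p])$. By Artin's vanishing theorem for affine varieties, $S[1/p]$ has \'etale $p$-cohomological dimension at most $d$.

By Thomason's theorem \cite{Tho,CM}, $\mathcal K=L\K/p^2$ is an \'etale hypersheaf on $S[1/p]$, and its homotopy sheaves of odd degree vanish. So a class of odd degree $r$ lifts to a section of $\tau_{\geq r+1}\mathcal K$. A product of $d+1$ such classes, of total degree $n$, lifts to a section of $\tau_{\geq n+d+1}\mathcal K$. The spectrum of global sections of that sheaf has trivial $\pi_n$.
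\end{proof}

\subsection{Contracting with two variables}

Recall that $\KH(S)=|\K(S[\Delta^\bullet])|$, where $S[\Delta^s]$ is a polynomial ring in $s$ variables. The range in which Lemma \ref{lem:C} compares $\K$-theory with $\TC$ shrinks as $s$ grows. It is therefore essential that only $s\leq2$ occurs in the following lemma.

\begin{lemma}\label{lem:contract}
The unit of $\TC(\bZ)/p^2$ maps to zero in $\pi_0$ of the $2$-skeleton of $|\TC(\bZ[\Delta^\bullet])/p^2|$.
\end{lemma}

\begin{proof}
The full realization vanishes \cite{Elm}. Indeed, $\TC/p^2$ commutes with geometric realizations of connective cyclotomic spectra \cite{CMM}, and $|\THH(\bZ[\Delta^\bullet])|=0$ because the simplicial ring $\bZ[\Delta^\bullet]$ is contractible. Each $\TC(\bZ[\Delta^s])/p^2$ is $(-1)$-connective. So the cofiber of the inclusion of the $2$-skeleton is $2$-connective, and that inclusion is an isomorphism on $\pi_0$.
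\end{proof}

\begin{proposition}\label{prop:KH}
Let $j\geq d+1$. If $\sigma\in\K_j(S;\bZ/p)$ maps to zero in $\pi_j(L\K(S)/p)$, then it maps to zero in $\KH_j(S;\bZ/p)$.
\end{proposition}

\begin{proof}
We first remove the $p$-torsion. By excision and nil-invariance \cite{Wei}, the fiber of $\KH(S)\to\KH(S')$ is the fiber of $\KH(S/p)\to\KH(S'/p)$. For a finitely generated $\bF_p$-algebra, the groups $\KH_r(-;\bZ/p)$ vanish above the dimension \cite{KST}. Hence $\KH_j(S;\bZ/p)$ injects into $\KH_j(S';\bZ/p)$. If $S'=0$ we are done. Otherwise $d\geq1$, and we replace $S$ by $S'$.

For $s\leq2$, the residue fields of $S[\Delta^s]$ now have transcendence degree at most $d+1$, over $F$ or over $\bF_p$. So Lemma \ref{lem:C} applies with $D=d+2$. It gives
\begin{equation}\label{eq:Cvanish}
\pi_rC(S[\Delta^s])=0\qquad\text{for }r>d\text{ and }s\leq2,
\end{equation}
and it shows that $\pi_dC(S[\Delta^2])$ is detected on residue fields.

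For a functor $E$ from rings to spectra, let $\Sk E$ be the $2$-skeleton of $|E(S[\Delta^\bullet])|$, and let $\overline\Sk E$ be the cofiber of $E(S)\to\Sk E$. There is a natural cofiber sequence
\[
\Sigma E_1\to\overline\Sk E\to\Sigma^2E_2,
\]
where the normalized term $E_s$ is a natural direct summand of $E(S[\Delta^s])$.

Apply the same construction over $\bZ$. By Lemma \ref{lem:contract}, there is a class $\eta\in\pi_1\overline\Sk(\TC/p^2)$ whose boundary is the unit. Let $a\in\pi_{-1}(\TC(\bZ[\Delta^2])/p^2)$ be its image in the normalized term of degree $2$.

Lift $\sigma$ to $\sigma'\in\pi_jY_\K(S)$, and let $\widetilde\sigma$ be the image of $\sigma'$ in $\pi_jY_\TC(S)$. The module structure over $\TC$ gives a map of simplicial spectra
\[
\TC(\bZ[\Delta^\bullet])/p^2\otimes Y_\TC(S)\to Y_\TC(S[\Delta^\bullet]).
\]
We obtain a class $\eta\widetilde\sigma\in\pi_{j+1}\overline\Sk Y_\TC$ with boundary $\widetilde\sigma$.

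We claim that $\eta\widetilde\sigma$ maps to zero in $\pi_{j+1}\overline\Sk C$. By \eqref{eq:Cvanish} for $s=1$, this group injects into $\pi_{j-1}C(S[\Delta^2])$, and our class goes to the image of $a\widetilde\sigma$. If $j>d+1$, the claim follows from \eqref{eq:Cvanish} for $s=2$. If $j=d+1$, it suffices to check that $a\widetilde\sigma$ vanishes at each residue field of $S[\Delta^2]$. For this it suffices that $\widetilde\sigma$ vanishes at each residue field $\kappa$ of $S$. If $\kappa$ has characteristic zero, then $Y_\TC(\kappa)=0$. Otherwise $\kappa$ has $p$-rank at most $d-1$, so $\TC(\kappa)/p$ has no homotopy above degree $d-1$ \cite{GL,CMM}, and $\pi_{d+1}Y_\TC(\kappa)=0$. This proves the claim.

Consequently $\eta\widetilde\sigma$ lifts to a class in $\pi_{j+1}\overline\Sk Y_\K$, whose boundary in $\pi_jY_\K(S)$ maps to $\widetilde\sigma$. By \eqref{eq:Cvanish} for $s=0$, the map $\pi_jY_\K(S)\to\pi_jY_\TC(S)$ is injective. So this boundary is $\sigma'$. Thus $\sigma'$ dies in $\Sk Y_\K$. It follows that $\sigma$ dies in $\Sk(\K/p)$, and hence in $\KH(S)/p$.
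\end{proof}

\subsection{Proof of the theorem}

\begin{proof}[Proof of Theorem \ref{thm:vorst}]
Since $S$ is singular, $c\geq d+1$. Choose generators $z_1,\dots,z_c$ of its maximal ideal, with $z_1=p$ in the unramified case. Let $k$ be its residue field. The trace $\K_*(S)\to\THH_*(S;k)$ is multiplicative and sends the unit $1+z_l$ to $dz_l$, up to sign. By a theorem of B\"okstedt and Rognes \cite{Rog}, there is a class $\widetilde\lambda\in\K_{2p-1}(\bZ)$ whose trace is $\lambda$. Define
\[
\sigma=\begin{cases}
\{1+z_1,\dots,1+z_{d+1}\}&\text{if $S$ is ramified,}\\
\{1+z_2,\dots,1+z_{d+2}\}&\text{if $S$ is unramified and $c\geq d+2$,}\\
\widetilde\lambda\cdot\{1+z_2,\dots,1+z_{d+1}\}&\text{if $S$ is unramified and $c=d+1$.}
\end{cases}
\]
Its degree $n$ is $d+1$ in the first two cases and $d+2p-1$ in the third.

By Lemma \ref{lem:THH}, the trace of $\sigma$ is nonzero in the $k$-vector space $\THH_n(S;k)$. So $\sigma$ is nonzero in $\K_n(S)/p\subseteq\K_n(S;\bZ/p)$. On the other hand, $\sigma$ is a product of $d+1$ classes of odd degree. By Lemma \ref{lem:odd} and Proposition \ref{prop:KH}, it maps to zero in $\KH_n(S;\bZ/p)$.

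Suppose that $B$ is $\K_n$-regular. Then it is $\K_r$-regular for all $r\leq n$ \cite{Vorst,Wei}, and in particular it is reduced. For reduced rings, $\K_r$-regularity passes to \'etale extensions \cite{vdK}, and it passes to filtered colimits. So $S$ is $\K_r$-regular for all $r\leq n$. It follows that $\K_r(S)\cong\KH_r(S)$ for $r\leq n$ \cite{Wei}, and hence that $\K_n(S;\bZ/p)\cong\KH_n(S;\bZ/p)$. This is a contradiction.
\end{proof}

\end{document}
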